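\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\de}{\partial}
\newcommand{\db}{\overline{\partial}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\ve}{\varepsilon}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\Re}{\mathrm{Re}\,}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rk}[theorem]{Remark}

\title[Complete K\"ahler domains and Ricci curvature]{Complete K\"ahler domains with Ricci curvature bounded below}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a bounded domain in $\C^n$ admits a complete K\"ahler metric with Ricci curvature bounded below if and only if it is the complement of an analytic subset in a pseudoconvex domain. Nothing is assumed about the boundary, the volume or the cohomology class of the metric.
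\end{abstract}
\maketitle

\section{Introduction}
A domain in a complex manifold is called complete K\"ahler if it admits a complete K\"ahler metric. Grauert \cite{Gr} proved that pseudoconvex domains in $\C^n$ have this property, and that the converse holds when the boundary is real analytic. He also saw that the converse fails in general: if $\Omega$ is pseudoconvex and $A\subset\Omega$ is an analytic subset, then $\Omega\setminus A$ is complete K\"ahler. There are much wilder examples, since $A$ can be replaced by any closed complete pluripolar set (see \cite[Theorem 5.1]{Wa}). Curvature conditions restore the converse. By a theorem of Mok and Yau \cite{MY}, a bounded domain is pseudoconvex exactly when it has a complete K\"ahler metric $\omega$ with $-C\omega\leq\Ric(\omega)\leq 0$.

The upper bound cannot be omitted here, as metrics of Poincar\'e type on the blowup of a punctured ball show. This leaves the problem of describing the domains which satisfy the lower bound alone. We show that they are precisely Grauert's examples.

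\begin{theorem}\label{main}
For a bounded domain $X\subset\C^n$ the following are equivalent:
\begin{itemize}
\item[(i)] $X$ admits a complete K\"ahler metric with Ricci curvature bounded below;
\item[(ii)] $X=\Omega\setminus A$, where $\Omega$ is a pseudoconvex domain and $A\subset \Omega$ is a closed analytic subset of codimension at least $2$, possibly empty.
\end{itemize}
\end{theorem}

In this case $\Omega$ is the envelope of holomorphy of $X$. The implication from (i) to (ii) comes from a statement which holds in any ambient manifold:

\begin{theorem}\label{local}
Let $X$ be a domain in a complex manifold $M$, and let $\omega$ be a complete K\"ahler metric on $X$ with Ricci curvature bounded below. Assume that $\omega$ is bounded below by the restriction of some Hermitian metric on $M$. Then there is a locally pseudoconvex open set $\Omega\subset M$ with $X\subset\Omega\subset\ov{X}$, such that $\Omega\setminus X$ is an analytic subset of $\Omega$.
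\end{theorem}

The lower bound on $\omega$ is automatic if $M$ has a K\"ahler metric with holomorphic sectional curvature at most $-1$, by the Schwarz lemma of Yau and Royden \cite{Y2,Ro}. We record two consequences.

\begin{corollary}\label{cor}
\emph{(a)} In Theorem \ref{local}, if $M$ is connected and $\omega$ has finite volume, then $M\setminus X$ is an analytic subset of $M$.

\emph{(b)} Let $K$ be a compact subset of a Stein manifold of dimension at least $2$, and let $V$ be an open neighborhood of $K$ with $V\setminus K$ connected. If $V\setminus K$ admits a complete K\"ahler metric with Ricci curvature bounded below, then $K$ is finite.
\end{corollary}

Earlier results in this direction restrict either the boundary or the metric. A complete K\"ahler domain in $\C^n$ is pseudoconvex if its boundary is $C^1$, by Ohsawa \cite{O1}, and more generally if it is the interior of its closure, by Diederich--Pflug \cite{DP}. A closed set with complete K\"ahler complement is complex analytic if it is a $C^1$ submanifold of real codimension $2$ \cite{O2}, or a real analytic set of codimension at least $3$ \cite{DF}, but smooth submanifolds with this property need not be complex \cite{DF}. For sets with no regularity, Anchouche \cite{An} proved Corollary \ref{cor}(b) assuming bounded bisectional curvature, locally finite volume near $K$, and the existence of a suitable Stein neighborhood of $K$ with vanishing second real cohomology. Recently, the complement of a domain in a Stein envelope was shown to be analytic when the domain has a complete K\"ahler-Einstein metric with negative Einstein constant \cite{KR}.

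In our setting $\omega$ is not assumed to have a potential or to be the curvature of a line bundle, and nothing is known about the size of $M\setminus X$. Thus there is no weight with which to start the $L^2$ method, and the extension theorems for currents across complete pluripolar sets \cite{EM,Sib,CWW} do not apply. The main step is to show that the region $\Omega$ where $\omega$ has locally finite mass is locally pseudoconvex, and that $\omega$ extends to it as a closed current. We deduce this from an estimate for harmonic functions on two-dimensional slices, whose constant does not depend on the metric. Once local potentials are available, the Ricci bound produces holomorphic functions which decay at infinity, and these cut out $\Omega\setminus X$.

In section \ref{sect1} we derive the consequences of Theorem \ref{local}, and reduce it to the existence of local potentials. These are constructed in section \ref{sect2}. In section \ref{sect3} we construct the metrics needed to finish the proof of Theorem \ref{main}.

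\section{Preliminary results}\label{sect1}
We write $dd^c=i\de\db$, $\beta=dd^c|z|^2$, $\Delta_\omega=\tr_\omega dd^c$ and $dV=\omega^n/n!$. On a connected complete K\"ahler manifold $(X,\omega)$, smoothing the distance from a point gives a smooth proper function $\rho\geq 0$, which differs from that distance by a bounded amount and satisfies
\begin{equation}\label{rho}
i\de\rho\wedge\db\rho\leq\omega.
\end{equation}

Suppose that $\Ric(\omega)\geq-\kappa\omega$ with $\kappa>0$. We use two standard estimates on geodesic balls $B_\omega(y,r)$. The gradient estimate of Cheng--Yau \cite{CY1} says that a positive harmonic function $v$ on $B_\omega(y,1)$ satisfies $|\de v|_\omega(y)\leq C(n,\kappa)v(y)$. In particular, for holomorphic functions $h$,
\begin{equation}\label{grad}
|\de h|_\omega(y)\leq C(n,\kappa)\sup_{B_\omega(y,1)}|h|.
\end{equation}
Next, by the Bishop--Gromov inequality there is $a=a(n,\kappa)>0$ with $\mathrm{Vol}\,B_\omega(y,r)\geq c_re^{-a\rho(y)}$ for $0<r\leq1$. The mean value inequality of Li--Schoen \cite{LS} then gives
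\begin{equation}\label{mean}
|h(y)|^2\leq C_r\,e^{a\rho(y)}\int_{B_\omega(y,r)}|h|^2dV,
\end{equation}
with $C_r$ independent of $y$ and $h$.

\begin{proof}[Proof of \emph{(i)}$\Rightarrow$\emph{(ii)} in Theorem \ref{main}, assuming Theorem \ref{local}]
Applying \eqref{grad} to the coordinate functions gives $\beta\leq C\omega$. By Theorem \ref{local} we have $X=\Omega\setminus A$ with $\Omega$ pseudoconvex and $A$ analytic. Removing from $\Omega$ the components of $A$ of codimension $1$ preserves pseudoconvexity.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}, assuming Theorem \ref{local}]
(a) The set $\Omega$ constructed in section \ref{sect2} consists of the points of $\ov{X}$ near which $\omega\wedge\beta^{n-1}$ is integrable. Locally $\omega\wedge\beta^{n-1}\leq C\omega^n$, so $\Omega=\ov{X}$. This set is open and closed, hence equal to $M$.

(b) Embed the Stein manifold in some $\C^N$, and choose an open set $V'$ with $K\subset V'\Subset V$. Since $\de V'$ is a compact subset of $V\setminus K$, the unit geodesic balls centered sufficiently near $K$ lie in $V'$. By \eqref{grad}, $\omega$ dominates a multiple of the Euclidean metric near $K$. So Theorem \ref{local} applies with $M=V$. The set $V\setminus\Omega$ is compact, and its complement in the Stein manifold is locally pseudoconvex, hence Stein. By Hartogs' theorem $V\setminus\Omega$ is empty. Therefore $K$ is a compact analytic set, and so it is finite.
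\end{proof}

The next lemma is the only place in the proof of Theorem \ref{local} where curvature is used.

\begin{lemma}\label{analytic}
In the setting of Theorem \ref{local}, let $U$ be a ball which is relatively compact in a coordinate chart. Suppose that $\omega=dd^c\varphi$ on $Y=U\cap X$, with $\varphi$ bounded above. Then $U\setminus X$ is an analytic subset of $U$.
\end{lemma}
\begin{proof}
Fix $x\in Y$, let $a$ be as in \eqref{mean}, and put
$$\Phi=m\varphi+2n\log|z-x|,\qquad m=\kappa+4a^2.$$
Then $\Ric(\omega)+dd^c\Phi\geq 4a^2\omega$. The open set $Y$ has a complete K\"ahler metric, namely the sum of $\omega$ and the Bergman metric of $U$. We apply Demailly's $L^2$ estimate \cite[Th\'eor\`eme 4.1]{De} to the anticanonical bundle and the metric $\omega$, regularizing the logarithm and passing to the limit. It shows that for every $\db$-closed $(0,1)$-form $\alpha$ on $Y$ for which the right side below is finite, the equation $\db u=\alpha$ is solvable, and its minimal solution satisfies
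\begin{equation}\label{hor}
\int_Y|u|^2e^{-\Phi}dV\leq\frac{1}{4a^2}\int_Y|\alpha|_\omega^2e^{-\Phi}dV.
\end{equation}

We insert an exponential weight by the argument of Berndtsson--Charpentier \cite{BC}. Let $\alpha=\db\zeta$, where $\zeta\in C^\infty_c(Y)$ equals $1$ near $x$. For $t>0$ let $w=a\min(\rho,t)$, and let $u_t$ be the minimal solution of $\db u=\alpha$ in $L^2(e^{w-\Phi}dV)$. As $w$ is bounded, $u_te^w$ is orthogonal to the holomorphic functions in $L^2(e^{-\Phi}dV)$. Hence \eqref{hor} and \eqref{rho} give
\[\begin{split}
\int_Y|u_t|^2e^{2w-\Phi}dV&\leq\frac{1}{4a^2}\int_Y|\alpha+u_t\db w|^2_\omega e^{2w-\Phi}dV\\
&\leq \frac{1}{2a^2}\int_Y|\alpha|_\omega^2e^{2a\rho-\Phi}dV+\frac12\int_Y|u_t|^2e^{2w-\Phi}dV.
\end{split}\]
We absorb the last term and take a weak limit $u$ as $t\to\infty$. The function $h=\zeta-u$ is holomorphic on $Y$, and $h(x)=1$ because $e^{-\Phi}$ is not integrable at $x$. Since $\Phi$ is bounded above, $\int_Y|h|^2e^{2a\rho}dV<\infty$.

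Let $p\in U\cap\de X$. We have $\omega\geq c\beta$ on $Y$, so there is $r\in(0,1]$ such that $B_\omega(y,r)\subset Y$ for all $y\in Y$ near $p$. By \eqref{mean}, $|h(y)|^2\leq Ce^{-a\rho(y)}$ for these $y$, and this tends to $0$ as $y\to p$. The extension of $h$ by zero is therefore continuous on $U$, and it is holomorphic by Rad\'o's theorem. As $x$ varies in $Y$ we obtain a family of holomorphic functions on $U$ whose common zero set is $U\setminus X$.
\end{proof}

\section{Proof of Theorem \ref{local}}\label{sect2}
The potentials required by Lemma \ref{analytic} are supplied by the following theorem, which has no curvature hypothesis. We say that $\omega$ has finite mass on a subset $U$ of a chart if $\int_{U\cap X}\omega\wedge\beta^{n-1}<\infty$.

\begin{theorem}\label{mass}
Let $\omega$ be a complete K\"ahler metric on a domain $X$ in a complex manifold $M$. Let $\Omega$ be the set of points of $\ov{X}$ which have a neighborhood where $\omega$ has finite mass. Then $\Omega$ is open and locally pseudoconvex, and the extension of $\omega$ by zero is a closed current on $\Omega$.
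\end{theorem}

A closed positive $(1,1)$-current has local plurisubharmonic potentials, which are locally bounded above and are smooth wherever the current is. So Theorem \ref{local} follows from Theorem \ref{mass} and Lemma \ref{analytic}.

We work in a setting which is stable under slicing. Call $(W,Y,\omega)$ \emph{admissible} if $Y\subset W\subset\C^n$ are open, $\omega\geq\beta$ is a K\"ahler form on $Y$, and there is a smooth function $\rho\geq0$ on $Y$ which satisfies \eqref{rho} and whose sublevel sets are closed in $W$. If $W$ is a chart of $M$, then $(W,X\cap W,\omega+\beta)$ is admissible, and so is its intersection with any complex affine subspace.

Put $E=W\setminus Y$. We say that $E$ is \emph{negligible} in a ball $V\subset W$ if there are smooth functions $V\to[0,1]$, each equal to $1$ near $E\cap V$, which tend to $0$ in the Euclidean Sobolev space $W^{1,2}(V)$.

Fix a smooth $\sigma:\mathbb{R}\to[0,1]$ with $\sigma=0$ on $(-\infty,1]$ and $\sigma=1$ on $[2,\infty)$. Let $\eta_t=\sigma(\rho/t)$ on $Y$ and $\eta_t=1$ on $E$. This function is smooth on $W$ and equals $1$ near $E$. It satisfies $i\de\eta_t\wedge\db\eta_t\leq Ct^{-2}\omega$ on $Y$, and tends pointwise to $1_E$ as $t\to\infty$. If $\omega$ has finite mass on a ball $V$, then $d\eta_t\to0$ in $L^2(V)$, so $1_E$ is almost everywhere constant on $V$. If moreover $V$ meets $Y$, we conclude that
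\begin{equation}\label{null}
E\cap V\text{ has measure zero, and }\eta_t\to0\text{ in }W^{1,2}(V).
\end{equation}
In particular $E$ is negligible in $V$. We need two facts in dimension $2$, which are proved at the end of the section.

\begin{lemma}\label{peak}
Let $(W,Y,\omega)$ be admissible with $n=2$. Let $0<\delta<R$, with $\{|z|\leq 2R\}\subset W$. Suppose that each point of
$$\{R\leq|z|\leq2R,\ \Re z_1\geq-3\delta\}$$
lies in a ball which meets $Y$ and on which $\omega$ has finite mass. Then $E$ is negligible in $\{|z|<\delta/2\}$.
\end{lemma}

\begin{lemma}\label{stokes}
Let $(W,Y,\omega)$ be admissible with $n=2$, and let $E$ be negligible in a ball $V$.

\emph{(a)} For every $\theta\in C^\infty_c(V)$ with $\theta\geq0$, the positive and negative parts of the measure $dd^c\theta\wedge\omega$ satisfy
$$\int_Y(dd^c\theta\wedge\omega)^+\leq\int_Y(dd^c\theta\wedge\omega)^-.$$

\emph{(b)} If $\omega$ has finite mass on $V$, then its extension by zero is closed on $V$.
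\end{lemma}

\begin{proof}[Proof of Theorem \ref{mass}]
By \eqref{null}, $\Omega$ is open and $\Omega\setminus X$ has measure zero. Hence in any chart we may replace $\omega$ by $\omega+\beta$. There is nothing more to prove if $n=1$, so let $n\geq2$. Write $z=(z',z'')\in\C^2\times\C^{n-2}$. By Fubini's theorem almost every slice $\{z''=\mathrm{const}\}$ is \emph{good}, in the sense that $\Omega\setminus X$ has measure zero in it and the restriction of $\omega$ has locally finite mass on its intersection with $\Omega$.

Let $\tilde\omega$ be the extension by zero. By \eqref{null} and Lemma \ref{stokes}(b), its restriction to each good slice of $\Omega$ is closed. Integrating in $z''$ gives $\de_1\tilde\omega_{2\ov{1}}=\de_2\tilde\omega_{1\ov{1}}$ as distributions. This holds in all linear coordinate systems, so $\de\tilde\omega(v,w,\ov{v})=0$ for all constant vectors $v,w$ of type $(1,0)$. Polarizing in $v$ gives $\de\tilde\omega=0$. As $\tilde\omega$ is real, it is closed.

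Suppose now that the intersection of $\Omega$ with some coordinate ball is not pseudoconvex. By \cite[Theorem 4.1.25]{Ho}, this intersection has a boundary point $p$ near which it contains $\{q<0\}$, where $q$ is a real quadratic polynomial with $q(p)=0$ and $dq(p)\neq0$, whose Levi form is negative on some vector in $\ker\de q(p)$. The point $p$ cannot lie on the boundary of the ball, which is pseudoconvex. Thus $p\in\de\Omega\subset\ov{X}$. We will show that $\omega$ has finite mass near $p$, which is a contradiction.

Choose affine coordinates centered at $p$ in which $q=-\Re z_1+O(|z|^2)$ and the Levi form is negative on $e_2$. Replacing $q$ by $q-\Lambda q^2$ with $\Lambda$ large does not change its sign near $0$, and makes its Levi form negative definite on the span of $e_1,e_2$. We then absorb the holomorphic quadratic terms into the coordinate $z_1$. In the new coordinates we have, near $0$,
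$$M\setminus\Omega\subset\{\Re z_1\leq L(z)\},$$
where $L$ is a Hermitian form which is negative definite on the span of $e_1,e_2$. Hence there are $c,C>0$ such that, near $0$,
\begin{equation}\label{shape}
M\setminus\Omega\subset\{\Re z_1\leq-c|z'|^2+C|z''|^2\}.
\end{equation}

Fix a small $R$ and let $\delta=cR^2/4$. By \eqref{shape}, Lemma \ref{peak} applies to every good slice with $|z''|$ small. In each of these slices the complement of $X$ is negligible in $\{|z'|<\delta/2\}$.

We now use a test function of the kind employed by Sibony \cite{Sib}. Let
$$r=\delta/5,\quad u(z')=\Re z_1+\frac c2|z'|^2+\frac{cr^2}{4},\quad K=\{r\leq|z'|\leq2r,\ u\geq0\}.$$
By \eqref{shape}, the compact set $K\times\{|z''|\leq s\}$ lies in $\Omega$ if $s$ is small. Let $\lambda$ be a smooth convex function which vanishes on $(-\infty,0]$ and has positive derivative on $(0,\infty)$. Let $\chi\geq0$ be a cutoff function supported in $\{|z'|<2r\}$ and equal to $1$ on $\{|z'|\leq r\}$. Since $u$ is strictly plurisubharmonic and $u(0)>0$, the function $\theta=\chi\lambda(u)$ satisfies
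$$dd^c\theta\geq(c'1_{V'}-C'1_K)\beta',\qquad\beta'=dd^c|z'|^2,$$
for some $c',C'>0$ and some neighborhood $V'\subset\{|z'|<r\}$ of $0$. By Lemma \ref{stokes}(a), on every good slice with $|z''|\leq s$ we have
$$c'\int_{X\cap(V'\times\{z''\})}\omega\wedge\beta'\leq C'\int_{X\cap(K\times\{z''\})}\omega\wedge\beta'.$$
The right side is integrable in $z''$. So $|e_1|^2_\omega$ and $|e_2|^2_\omega$ are integrable near $0$.

The form $L$ is also negative definite on the span of $e_1$ and $v$, for every $v$ near $e_2$ with $v_1=0$. After a linear change of $z_2,\dots,z_n$, the same argument shows that $|v|_\omega^2$ is integrable near $0$. These vectors together with $e_1$ span $\C^n$, and so $\omega$ has finite mass near $p$.
\end{proof}

Both lemmas rest on one estimate. Let $(W,Y,\omega)$ be admissible with $n=2$, and let $B\Subset W$ be a ball. For a $(0,1)$-form $\alpha$ put
$$\|\alpha\|_\omega^2=\int_{Y\cap B}|\alpha|^2_\omega\,dV=\int_{Y\cap B}i\ov{\alpha}\wedge\alpha\wedge\omega.$$
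Let $H$ be the completion of $C^\infty_c(Y\cap B)$ for the norm $\|\db u\|_\omega$. Since $\omega\geq\beta$, extension by zero embeds $H$ continuously in $W^{1,2}_0(B)$, and $du=0$ almost everywhere on $E\cap B$ for $u\in H$.

\begin{lemma}\label{key}
Let $\psi$ be a smooth complex-valued function near $\ov{B}$ which is holomorphic near $E\cap\ov{B}$. Let $u\in H$ minimize $\|\db\psi-\db u\|_\omega$. Then
$$\|\psi-u\|_{W^{1,2}(B)}\leq C\|\psi\|_{W^{1,2}(\de B)},$$
where $C$ depends only on $B$.
\end{lemma}

The proof is a weighted form of Siu's Bochner formula \cite{Siu}. The unweighted form is the usual way to show that harmonic functions of finite energy on a complete K\"ahler manifold are pluriharmonic (see \cite{NR}).

\begin{proof}
The form $\db\psi$ has compact support in $Y\cap\ov{B}$, so $\|\db\psi\|_\omega$ is finite and $u$ exists. Let $f=\psi-u$, $\alpha=\db f$ and $\gamma=dd^cf$. Then $\|\alpha\|_\omega<\infty$, and the Euler--Lagrange equation is $\gamma\wedge\omega=0$. By elliptic regularity $f$ is smooth on $Y\cap\ov{B}$, and it equals $\psi$ on $Y\cap\de B$.

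Consider the semipositive form $S=i\ov{\alpha}\wedge\alpha$. Since $\gamma$ is a primitive $(1,1)$-form on a surface,
$$\db S=-\ov{\gamma}\wedge\alpha,\qquad dd^cS=-\ov{\gamma}\wedge\gamma=|\gamma|_\omega^2\,dV.$$
We may assume that $B=\{\tau>0\}$ with $\tau=r^2-|z|^2$. Then
$$d\big(i\tau\,\db S+i\de\tau\wedge S\big)=\tau|\gamma|_\omega^2\,dV+\beta\wedge S.$$
The function $\chi=1-\eta_t$ has compact support in $Y\cap\ov{B}$, so Stokes' theorem gives
\begin{multline*}
\int_B\chi^2\big(\tau|\gamma|_\omega^2\,dV+\beta\wedge S\big)\\
=\int_{\de B}\chi^2\,i\de\tau\wedge S-2\int_B\chi\,d\chi\wedge\big(i\tau\,\db S+i\de\tau\wedge S\big).
\end{multline*}
The boundary integrand involves only the restriction of $\alpha$ to the complex tangent line of $\de B$, where $\alpha=\db\psi$. So the boundary term is at most $C\|\psi\|^2_{W^{1,2}(\de B)}$. We have $|d\chi|_\omega\leq C/t$, and $|\de\tau|_\omega\leq C$ because $\omega\geq\beta$. By the Cauchy--Schwarz inequality, for $t\geq1$ the last term is at most
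$$\int_B\chi^2\tau|\gamma|_\omega^2\,dV+\frac Ct\|\alpha\|^2_\omega.$$
Letting $t\to\infty$ we obtain $\int_{Y\cap B}\beta\wedge S\leq C\|\psi\|^2_{W^{1,2}(\de B)}$. As $\db f=0$ almost everywhere on $E\cap B$, this bounds the Euclidean norm $\|\db f\|_{L^2(B)}$.

Finally, extend $\psi|_{\de B}$ to a function $\tilde\psi$ with $\|\tilde\psi\|_{W^{1,2}(B)}\leq C\|\psi\|_{W^{1,2}(\de B)}$. Then $f-\tilde\psi$ belongs to $W^{1,2}_0(B)$, on which $\|\db\cdot\|_{L^2(B)}$ is an equivalent norm. The lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{peak}]
Let $\zeta$ be a smooth function which equals $1$ for $\Re z_1\leq-3\delta$ and vanishes for $\Re z_1\geq-2\delta$. By \eqref{null}, $(1-\zeta)\eta_t\to0$ in $W^{1,2}(\{R<|z|<2R\})$. By Fubini's theorem there is a ball $B$, centered at $0$ and of radius between $R$ and $2R$, such that this convergence holds in $W^{1,2}(\de B)$ along a sequence of values of $t$.

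Let $g_N=e^{N(z_1+\delta)}$. Then $g_N\zeta\to0$ in $C^1(\ov{B})$ as $N\to\infty$. So we can choose $t_N$ such that
$$\psi_N=g_N\big(\zeta+(1-\zeta)\eta_{t_N}\big)\to0\quad\text{in }W^{1,2}(\de B).$$
Near $E$ we have $\psi_N=g_N$. By Lemma \ref{key} and the definition of $H$, there are $u_N\in C^\infty_c(Y\cap B)$ with $\psi_N-u_N\to0$ in $W^{1,2}(B)$. On $V=\{|z|<\delta/2\}$ the functions $1/g_N$ are bounded in $C^1$. Hence $w_N=(\psi_N-u_N)/g_N$ tends to $0$ in $W^{1,2}(V)$, and it equals $1$ near $E\cap V$. The functions $\sigma(2\Re w_N)$ show that $E$ is negligible in $V$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{stokes}]
Let $\theta\in C^\infty_c(V)$ with $0\leq\theta\leq1$, and let $\psi_j$ be the functions in the definition of negligibility. After passing to a subsequence, there is a ball $B\Subset V$ containing the support of $\theta$ such that $\psi_j\to0$ in $W^{1,2}(\de B)$.

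Exhaust $Y\cap B$ by increasing smoothly bounded open sets $D_k\Subset Y\cap B$. For a smooth function $\psi$, let $P_k\psi$ be the continuous function on $B$ which is $\omega$-harmonic in $D_k$ and equal to $\psi$ elsewhere. If $\|\db\psi\|_\omega<\infty$, then $\db(\psi-P_k\psi)$ is the orthogonal projection of $\db\psi$ onto $\db W^{1,2}_0(D_k)$. In that case $\psi-P_k\psi$ converges in $H$ to the minimizer of $\|\db\psi-\db u\|_\omega$. By Lemma \ref{key} it follows that
$$\lim_{j\to\infty}\lim_{k\to\infty}\|P_k\psi_j\|_{L^2(B)}=0.$$
For fixed $j$ the set $\{\theta>\psi_j\}$ is relatively compact in $Y\cap B$, so it lies in $D_k$ for large $k$. The maximum principle then gives $0\leq P_k\theta\leq P_k\psi_j$. Therefore
\begin{equation}\label{zero}
P_k\theta\to0\quad\text{in }L^2(B).
\end{equation}

(a) Solve $dd^cg_k\wedge\omega=-\beta^2$ in $D_k$, with $g_k=0$ on $\de D_k$. The functions $g_k$ are positive in $D_k$ and increase with $k$. For $N>0$ the function $p_k=1-e^{-Ng_k}$ is superharmonic, and $p_k-Ng_k$ vanishes to second order on $\de D_k$. Green's formula gives
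\begin{gather*}
\int_{D_k}(p_k-Ng_k)\,dd^c\theta\wedge\omega=\int_{D_k}\theta\,dd^c(p_k-Ng_k)\wedge\omega\leq N\int_{D_k}\theta\,\beta^2,\\
\int_{D_k}g_k\,dd^c\theta\wedge\omega=\int_{D_k}g_k\,dd^c(\theta-P_k\theta)\wedge\omega=\int_{D_k}(P_k\theta-\theta)\,\beta^2.
\end{gather*}
Adding $N$ times the second line to the first, and using $0\leq p_k\leq1$, we get
$$\int_{D_k}p_k\,(dd^c\theta\wedge\omega)^+\leq\int_Y(dd^c\theta\wedge\omega)^-+N\int_{D_k}P_k\theta\,\beta^2.$$
Now let $k\to\infty$ and then $N\to\infty$, using \eqref{zero} and monotone convergence.

(b) In dimension $2$, finite mass means that constant $1$-forms are square integrable for $\omega$. So $\|\db\theta\|_\omega<\infty$, and \eqref{zero} shows that $\theta\in H$. Taking real parts, there are $\theta_k\in C^\infty_c(Y\cap B)$ with $d\theta_k\to d\theta$ in $L^2(Y\cap B,\omega)$. For every constant $1$-form $\xi$,
$$\int_Y\omega\wedge d(\theta\xi)=\lim_{k\to\infty}\int_Y\omega\wedge d(\theta_k\xi)=0.$$
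The forms $\theta\xi$ span the space of test $1$-forms on $V$.
\end{proof}

\begin{rk}
The K\"ahler case of the Mok--Yau criterion follows from what we have proved. If $X$ is bounded and $-C\omega\leq\Ric(\omega)\leq0$, then $\log(\omega^n/\beta^n)$ is plurisubharmonic on $X=\Omega\setminus A$. It is locally bounded above on $\Omega$, because $A$ has codimension at least $2$. Together with $\beta\leq C\omega$ this bounds $\omega$ near $A$, so completeness forces $A=\emptyset$.
\end{rk}

\begin{rk}
The K\"ahler condition is essential. The region between two concentric spheres in $\C^n$, $n\geq2$, has a complete Hermitian metric of bounded curvature, obtained by dividing $\beta$ by the square of a defining function. We do not know whether the lower bound on $\omega$ in Theorem \ref{local} is needed, or whether Theorem \ref{main} holds for all unbounded domains.
\end{rk}

\section{The converse}\label{sect3}
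The remaining implication in Theorem \ref{main} is contained in the following result.

\begin{theorem}\label{conv}
Let $\Omega\subset\C^n$ be a bounded pseudoconvex domain and $A\subsetneq\Omega$ a closed analytic subset. Then $X=\Omega\setminus A$ admits a complete K\"ahler metric $\omega$ with $\Ric(\omega)\geq-\omega$.
\end{theorem}

The singularities of $A$ may get arbitrarily bad near $\de\Omega$, so we use a twisted K\"ahler-Einstein equation instead of an explicit formula. As in \cite{MY}, completeness will come from gradient estimates on an exhaustion.

\begin{proof}
Write $A=\{g=0\}$ for a holomorphic map $g:\Omega\to\C^N$. Let $\delta$ be the Euclidean distance to $\de\Omega$, let $\{F_k\}$ be an orthonormal basis of the holomorphic functions in $L^2(\Omega,\delta\beta^n)$, and put $\psi=\sum|F_k|^2$. This function is smooth and strictly plurisubharmonic. Since $-\log\delta$ is plurisubharmonic, the Ohsawa--Takegoshi theorem \cite{OT} for extension from a point gives $\psi\geq c/\delta$. So $\psi$ is an exhaustion function. The Cauchy estimates and the Cauchy--Schwarz inequality give
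\begin{equation}\label{psi}
dd^c\psi\leq C\delta^{-2n-3}\beta\leq C'\psi^{2n+3}\beta,\qquad i\de\psi\wedge\db\psi\leq\psi\,dd^c\psi.
\end{equation}

Exhaust $\Omega$ by smoothly bounded strictly pseudoconvex domains $\Omega_j$, with defining functions $r_j$. By Cheng--Yau \cite{CY2}, for every $f\in C^\infty(\ov{\Omega}_j)$ the equation $(dd^cv)^n=e^{v-f}\beta^n$ has a smooth solution on $\Omega_j$ such that $dd^cv$ is a complete K\"ahler metric and $v+(n+1)\log(-r_j)$ is bounded. Put
$$f_j=(n+1)\log(|g|^2+1/j).$$
Let $\hat v_j$ be the solution for $f=f_j$, and $v_j$ the solution for $f=f_j+\psi$. Write $\hat\omega_j=dd^c\hat v_j$ and $\omega_j=dd^cv_j$. Both choices of $f$ are plurisubharmonic, so both metrics have Ricci curvature at least $-1$. In particular the Omori--Yau maximum principle \cite{Y1} holds for them, and by \eqref{grad},
\begin{equation}\label{low}
\beta\leq C\hat\omega_j,\qquad\beta\leq C\omega_j.
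\end{equation}
Here and below the constants are independent of $j$.

We first control the distance to $\de\Omega$. The function $u_j=v_j-\hat v_j-\psi$ is bounded on $\Omega_j$, and $\omega_j^n=e^{u_j}\hat\omega_j^n$. Let $G_j=\tr_{\omega_j}dd^c\psi$, which is positive and bounded on $\Omega_j$. The arithmetic-geometric mean inequality, \eqref{psi} and \eqref{low} give
\begin{gather*}
\Delta_{\omega_j}u_j\leq n-ne^{-u_j/n}-G_j,\\
\Delta_{\hat\omega_j}(u_j-\psi)\geq ne^{u_j/n}-n-C\psi^{2n+3}.
\end{gather*}
We apply the maximum principle to $-u_j$ and to $u_j-\psi$. Since $e^{-\psi/n}\psi^{2n+3}$ is bounded, the result is
$$0\leq u_j\leq\psi+C.$$
The Bochner formula for $G_j=\sum|\de F_k|^2_{\omega_j}$ gives $\Delta_{\omega_j}\log G_j\geq-1$. Hence for $0<\ve\leq1$,
$$\Delta_{\omega_j}(\log G_j-\ve u_j)\geq\ve G_j-(n+1).$$
By the maximum principle and $u_j\geq0$, we have $G_j\leq(n+1)\ve^{-1}e^{\ve u_j}$ everywhere. At a given point we choose $\ve=1/(1+u_j)$, and find $G_j\leq C(1+\psi)$. With \eqref{psi} this yields
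\begin{equation}\label{lip1}
|\de\log(1+\psi)|_{\omega_j}\leq C.
\end{equation}

Next we bound $v_j$. Let $K\subset\Omega$ be compact, $x\in K\setminus A$, and $j$ large. If $c_K>0$ is small, the Euclidean ball $B$ with center $x$ and radius $s=c_K|g(x)|$ lies in a fixed compact subset of $\Omega$, and $|g|\leq2|g(x)|$ on $B$. The function
$$w=-(n+1)\log\big(1-|z-x|^2/s^2\big)+n\log(n+1)-2n\log s$$
solves $(dd^cw)^n=e^w\beta^n$ on $B$ and tends to infinity at $\de B$. At a maximum point of $v_j-w$ we have $v_j-w\leq f_j+\psi$. Therefore
\begin{equation}\label{up}
v_j\leq f_j-n\log|g|^2+C_K\quad\text{on }K\setminus A.
\end{equation}
Also $v_j\geq f_j-C$ by \eqref{low}. So on compact subsets of $X$ the functions $v_j$ are uniformly bounded, and the equation and \eqref{low} show that the metrics $\omega_j$ are uniformly equivalent to $\beta$. By the Evans--Krylov and Schauder estimates, a subsequence of $v_j$ converges in $C^\infty_{\rm loc}(X)$ to a function $v$. The form $\omega=dd^cv$ is a K\"ahler metric with $\Ric(\omega)\geq-\omega$, and by \eqref{up},
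\begin{equation}\label{pole}
v\leq\log|g|^2+C_K\quad\text{on }K\setminus A.
\end{equation}

It remains to control the distance to $A$. Each point of $\Omega$ has a neighborhood covered by analytic discs whose boundaries lie in a compact subset of $X$. So the plurisubharmonic functions $v_j$ are uniformly bounded above on compact subsets of $\Omega$. By \eqref{lip1}, the unit $\omega_j$-balls centered in $K$ lie in a fixed compact set $K'\subset\Omega$. Choose $b$ with $v_j\leq b-1$ on $K'$ for large $j$. The function $b-v_j(z)+n|\zeta|^2$ is harmonic on $\Omega_j\times\C$ for the metric $\omega_j+dd^c|\zeta|^2$, and positive on $K'\times\C$. The gradient estimate at points of $K\times\{0\}$ gives
\begin{equation}\label{lip2}
|\de\log(b-v_j)|_{\omega_j}\leq C\quad\text{on }K.
\end{equation}

The estimates \eqref{lip1} and \eqref{lip2} pass to the limit on $X$. By the first, a curve of finite $\omega$-length in $X$ stays in a compact set $K\subset\Omega$. By the second, $v$ is bounded below along it, so by \eqref{pole} it stays away from $A$. Thus it remains in a compact subset of $X$, and $\omega$ is complete.
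\end{proof}

\begin{thebibliography}{99}
\bibitem{An} B. Anchouche, {\em Analyticity of compact complements of complete K\"ahler manifolds}, Proc. Amer. Math. Soc. {\bf 137} (2009), 3037--3044.
\bibitem{BC} B. Berndtsson, P. Charpentier, {\em A Sobolev mapping property of the Bergman kernel}, Math. Z. {\bf 235} (2000), 1--10.
\bibitem{CWW} B.-Y. Chen, J. Wu, X. Wang, {\em Ohsawa-Takegoshi type theorem and extension of plurisubharmonic functions}, Math. Ann. {\bf 362} (2015), 305--319.
\bibitem{CY1} S.-Y. Cheng, S.-T. Yau, {\em Differential equations on Riemannian manifolds and their geometric applications}, Comm. Pure Appl. Math. {\bf 28} (1975), 333--354.
\bibitem{CY2} S.-Y. Cheng, S.-T. Yau, {\em On the existence of a complete K\"ahler metric on noncompact complex manifolds and the regularity of Fefferman's equation}, Comm. Pure Appl. Math. {\bf 33} (1980), 507--544.
\bibitem{De} J.-P. Demailly, {\em Estimations $L^2$ pour l'op\'erateur $\db$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete}, Ann. Sci. \'Ecole Norm. Sup. (4) {\bf 15} (1982), 457--511.
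\bibitem{DF} K. Diederich, J.E. Forn\ae ss, {\em Thin complements of complete K\"ahler domains}, Math. Ann. {\bf 259} (1982), 331--341.
\bibitem{DP} K. Diederich, P. Pflug, {\em \"Uber Gebiete mit vollst\"andiger K\"ahlermetrik}, Math. Ann. {\bf 257} (1981), 191--198.
\bibitem{EM} H. El Mir, {\em Sur le prolongement des courants positifs ferm\'es}, Acta Math. {\bf 153} (1984), 1--45.
\bibitem{Gr} H. Grauert, {\em Charakterisierung der Holomorphiegebiete durch die vollst\"andige K\"ahlersche Metrik}, Math. Ann. {\bf 131} (1956), 38--75.
\bibitem{Ho} L. H\"ormander, {\em Notions of convexity}, Progr. Math., 127, Birkh\"auser, Boston, 1994.
\bibitem{LS} P. Li, R. Schoen, {\em $L^p$ and mean value properties of subharmonic functions on Riemannian manifolds}, Acta Math. {\bf 153} (1984), 279--301.
\bibitem{MY} N. Mok, S.-T. Yau, {\em Completeness of the K\"ahler-Einstein metric on bounded domains and the characterization of domains of holomorphy by curvature conditions}, Proc. Sympos. Pure Math. {\bf 39}, Part 1 (1983), 41--59.
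\bibitem{NR} T. Napier, M. Ramachandran, {\em Structure theorems for complete K\"ahler manifolds and applications to Lefschetz type theorems}, Geom. Funct. Anal. {\bf 5} (1995), 809--851.
\bibitem{O1} T. Ohsawa, {\em On complete K\"ahler domains with $C^1$-boundary}, Publ. Res. Inst. Math. Sci. {\bf 16} (1980), 929--940.
\bibitem{O2} T. Ohsawa, {\em Analyticity of complements of complete K\"ahler domains}, Proc. Japan Acad. Ser. A {\bf 56} (1980), 484--487.
\bibitem{OT} T. Ohsawa, K. Takegoshi, {\em On the extension of $L^2$ holomorphic functions}, Math. Z. {\bf 195} (1987), 197--204.
\bibitem{Ro} H.L. Royden, {\em The Ahlfors-Schwarz lemma in several complex variables}, Comment. Math. Helv. {\bf 55} (1980), 547--558.
\bibitem{Sib} N. Sibony, {\em Quelques probl\`emes de prolongement de courants en analyse complexe}, Duke Math. J. {\bf 52} (1985), 157--197.
\bibitem{Siu} Y.-T. Siu, {\em The complex-analyticity of harmonic maps and the strong rigidity of compact K\"ahler manifolds}, Ann. of Math. (2) {\bf 112} (1980), 73--111.
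\bibitem{Wa} X. Wang, {\em On the Ohsawa-Takegoshi $L^2$ extension theorem and removable singularities of plurisubharmonic functions}, arXiv:2304.11007.
\bibitem{Y1} S.-T. Yau, {\em Harmonic functions on complete Riemannian manifolds}, Comm. Pure Appl. Math. {\bf 28} (1975), 201--228.
\bibitem{Y2} S.-T. Yau, {\em A general Schwarz lemma for K\"ahler manifolds}, Amer. J. Math. {\bf 100} (1978), 197--203.
\bibitem{KR} {\em K\"ahler-Ricci flow from positive closed currents on noncompact complex manifolds}, preprint, arXiv:2612.49307.
\end{thebibliography}
\end{document}
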